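\documentclass[12pt]{amsart}
\usepackage{amssymb,times}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{q}[thm]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bdry}{\partial}
\newcommand{\s}{\vskip.1in}
\newcommand{\n}{\noindent}
\newcommand{\be}{\begin{enumerate}}
\newcommand{\ee}{\end{enumerate}}
\newcommand{\dehn}{Dehn^+(S,\bdry S)}
\newcommand{\rk}{\operatorname{rank}}

\begin{document}

\title[Stein fillings and Hilbert's tenth problem]{Stein fillings of contact 3-manifolds and Hilbert's tenth problem}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that the Betti numbers of the Stein fillings of a contact 3-manifold cannot be computed from an open book decomposition: no algorithm decides whether there is a Stein filling with $b_1>1$, or one with $b_2^+>1$. Any recursively enumerable set of positive integers can be encoded in the first homology groups of the Stein fillings of a single hyperbolic contact 3-manifold, and in the positive factorizations of a single surface diffeomorphism.
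\end{abstract}

\maketitle

\section{Introduction}

Let $(S,h)$ be an open book decomposition supporting a closed contact 3-manifold $(M,\xi)$, and write $R_\gamma$ for the positive Dehn twist about a curve $\gamma\subset S$. A {\em positive factorization} of $h$ is an expression $h=R_{\gamma_1}\cdots R_{\gamma_k}$ in which every $\gamma_i$ is homologically nontrivial. It determines a Stein filling $W$ of $(M,\xi)$, with
$$H_1(W)=H_1(S)/\langle \gamma_1,\dots,\gamma_k\rangle.$$
A given $h$ may have many positive factorizations. In this paper we ask how complicated the resulting collection of homology groups can be.

Our motivation comes from the work of Honda, Kazez and Mati\'c \cite{HKM}. They characterized tightness by the right-veering property of all supporting open books, and proposed as a goal that tightness and fillability be read off from just one. For a fillable contact structure one would further like to read off what the fillings are. This has been done in many cases, beginning with Eliashberg's theorem on $S^3$ \cite{El1}. We show that it cannot be done in general, even if we ask only for Betti numbers.

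\begin{thm}\label{betti}
There is no algorithm which, given a surface $S$ and a positive factorization of a diffeomorphism $h$, decides whether the contact manifold supported by $(S,h)$ has a Stein filling $W$ with $b_1(W)>1$. Nor is there one which decides whether it has a Stein filling with $b_2^+(W)>1$. Both statements remain true for exact fillings, and when the 3-manifold is required to be hyperbolic.
\end{thm}

The same complexity is already present in one contact manifold. Recall that a set of integers is {\em recursively enumerable} if some algorithm lists its elements.

\begin{thm}\label{universal}
Let $E$ be a recursively enumerable set of positive integers. There exist a closed hyperbolic contact 3-manifold $(M,\xi)$, all of whose exact fillings have abelian fundamental group, and a supporting open book $(S,h)$, such that the following are equivalent for every $n\geq 1$:
\be
\item $n\in E$.
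\item $h$ has a positive factorization with $H_1(S)/\langle \gamma_1,\dots,\gamma_k\rangle\cong \Z^2\oplus\Z/n$.
\item $(M,\xi)$ has a Stein filling $W$ with $H_1(W)\cong\Z^2\oplus\Z/n$.
\item $(M,\xi)$ has an exact filling $W$ with $H_1(W)\cong\Z^2\oplus\Z/n$.
\ee
\end{thm}

\n
The positive factorizations of any $h$ can be listed, because mapping class groups have solvable word problem. Hence the sets of integers described by condition (2) are precisely the recursively enumerable ones. We may take $E$ to be the set of primes, for example, or a set for which membership is undecidable.

Unsolvable problems about 4-manifolds usually come from group theory, as does the unsolvability of Hurwitz equivalence for braid factorizations \cite{LT}. Here the invariants of each individual filling are computed by linear algebra. The difficulty lies in deciding whether a filling with given invariants exists, and we show that this problem contains Hilbert's tenth problem. We do not settle whether Stein fillability itself is decidable, since all our examples are Stein fillable.

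Ozbagci and Stipsicz \cite{OS} used torsion in $H_1$ to distinguish infinitely many Stein fillings of one contact manifold. The constructions closest to ours are those of Akbulut and Yasui \cite{AY}, who reglue $T^2\times D^2$ by contactomorphisms of $T^3$, and of Baykur and Van Horn-Morris \cite{BV}, who vary a factorization coming from the star relation. Planar examples were recently found by Baykur \cite{Ba} and Ozbagci \cite{Oz}. We use many copies of $T^3$ at once and couple them by Legendrian surgery. A theorem of Christian and Menke \cite{CM} then guarantees that no unexpected fillings appear.

\section{Fillings and open book decompositions}\label{background}

In this section we collect the results we will quote. Manifolds are oriented, contact structures are positive and cooriented, and homology has integer coefficients unless otherwise indicated.

Let $(W,\omega)$ be a compact symplectic 4-manifold with $\bdry W=M$. It is a {\em weak filling} of $(M,\xi)$ if $\omega|_\xi>0$. It is a {\em strong filling} if $\omega$ has a primitive near $M$ which restricts to a contact form for $\xi$, and an {\em exact filling} if there is such a primitive on all of $W$. Stein fillings are exact. A filling is {\em minimal} if it contains no symplectic sphere of square $-1$. We always regard the identification of $\bdry W$ with $M$ as part of the filling. Fillings of connected manifolds are taken to be connected.

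A positive factorization of $h$ describes a Lefschetz fibration over the disk with fiber $S$. Its total space is a Stein filling of the contact manifold supported by $(S,h)$ \cite{LP,AO,Pl}, and is homotopy equivalent to $S$ with a disk attached along each $\gamma_i$. In the other direction, an algorithm of Akbulut and Ozbagci \cite{AO} turns a Legendrian handlebody diagram of a Stein domain \cite{Go} into a positive factorization. The resulting open book supports the contact structure on the boundary \cite{Pl}.

We need two theorems which decompose fillings. The first is from \cite{El1}; see also \cite{CE}.

\begin{thm}[Eliashberg]\label{sum}
Suppose $(M',\xi')$ is obtained from a possibly disconnected contact 3-manifold $(M,\xi)$ by a contact connected sum. Up to deformation, every weak filling of $(M',\xi')$ is obtained by attaching a 1-handle to a weak filling of $(M,\xi)$, with the connected sum sphere as belt sphere. If the symplectic form on the first filling is exact, the form on the second may be taken to be exact.
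\end{thm}

Let $S_+$ and $S_-$ denote positive and negative stabilization of a Legendrian knot, performed inside a standard neighborhood of the knot. The second theorem is from \cite{CM}.

\begin{thm}[Christian-Menke]\label{mixed}
Let $L$ be a Legendrian knot in a closed contact 3-manifold $(M,\xi)$, and let $(M',\xi')$ be the result of Legendrian surgery on $S_+S_-(L)$. Every exact filling of $(M',\xi')$ is obtained from an exact filling of $(M,\xi)$ by attaching a symplectic 2-handle along $S_+S_-(L)$.
\end{thm}

\n
{\bf Remark.} The theorem is obtained by splitting the filling along a solid torus whose boundary lies in the standard neighborhood of $L$. Outside this neighborhood the boundaries of the two fillings are identified by the identity map. This is what allows us to apply the theorem to one component of a link after another.

\s
Finally, let $\xi_1=\ker(\cos\theta\,dq_1+\sin\theta\,dq_2)$ be the standard contact structure on $T^3$, the boundary of the disk cotangent bundle $T^2\times D^2$. The two parts of the following theorem are proved in \cite{We} and \cite{EP}, respectively.

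\begin{thm}[Wendl, Eliashberg-Polterovich]\label{torus}
$\mbox{}$
\be
\item Every minimal strong filling of $(T^3,\xi_1)$ is symplectically deformation equivalent to $T^2\times D^2$.
\item Every contactomorphism of $(T^3,\xi_1)$ preserves the subgroup $\Pi\subset H_1(T^3)$ carried by the torus $\{\theta=0\}$.
\ee
\end{thm}

\n
The equivalence in (1) need not be the identity on the boundary. This freedom will provide the unknowns in our Diophantine equations.

\section{The 3-torus}\label{T3}

Let $P$ be a torus with three holes. Choose disjoint curves $\alpha_1,\alpha_2,\alpha_3$ which cut $P$ into three pairs-of-pants, each containing one component of $\bdry P$, and a curve $\beta$ which meets each $\alpha_i$ once. These four curves form a basis of $H_1(P)$. Orient them so that $R_{\alpha_i}(\beta)=\beta+\alpha_i$ in homology, and put $\alpha=\alpha_1+\alpha_2+\alpha_3$.

Let $T=R_{\alpha_1}R_{\alpha_2}R_{\alpha_3}$, and let $\Delta$ be the product of the three boundary twists. The star relation \cite{Ge} says that $(TR_\beta)^3=\Delta$. We rewrite it as
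$$\psi:=\Delta T^{-3}=R_{T(\beta)}R_{T^2(\beta)}R_{T^3(\beta)}.$$
The open book $(P,\psi)$ supports $(T^3,\xi_1)$; see \cite[Proposition~2]{BV}. Since $\psi$ commutes with each $R_{\alpha_i}$, conjugation by $R_{\alpha_1}^{-a}R_{\alpha_2}^{-b}$ gives a positive factorization $F_{a,b}$ of $\psi$ for each $(a,b)\in\Z^2$. Its three curves have the classes
$$\beta-a\alpha_1-b\alpha_2+j\alpha,\qquad j=1,2,3,$$
and so span the subgroup $\langle \beta-a\alpha_1-b\alpha_2,\ \alpha\rangle$.

The kernel of the surjection $H_1(P)\to H_1(T^3)$ dies in every filling. It therefore lies in the intersection of these subgroups, which is $\langle\alpha\rangle$. As $H_1(T^3)\cong\Z^3$, the kernel equals $\langle\alpha\rangle$. Thus
$$x=[\alpha_1],\qquad y=[\alpha_2],\qquad z=[\beta]$$
form a basis of $H_1(T^3)$, and the filling given by $F_{a,b}$ has first homology $H_1(T^3)/\langle z-ax-by\rangle$. We now show that nothing else can happen.

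\begin{lemma}\label{kernel}
Let $W$ be a connected weak filling of a nonempty disjoint union of copies of $(T^3,\xi_1)$, and suppose its symplectic form is exact. Then $\bdry W$ is connected, $W$ is diffeomorphic to $T^2\times D^2$, and the kernel of $H_1(T^3)\to H_1(W)$ is generated by $z-ax-by$ for some $a,b\in\Z$.
\end{lemma}

\begin{proof}
Since the symplectic form is exact, a deformation near the boundary makes $W$ a strong filling, still with exact symplectic form \cite{El2}.

To see that the boundary is connected we use a capping argument, as in \cite{Et}. The complement of a small Weinstein neighborhood of the Clifford torus in $\mathbb{CP}^2$ has concave boundary $(T^3,\xi_1)$ and contains a line. If $\bdry W$ were disconnected, we could glue rescaled copies of this complement to all boundary components but one. After blowing down, we would have a minimal strong filling of $(T^3,\xi_1)$ with $b_2^+>0$. This contradicts Theorem~\ref{torus}(1).

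Now $W$ is minimal by exactness, so it is deformation equivalent to $T^2\times D^2$. By Gray's theorem, the induced diffeomorphism of boundaries is isotopic to a contactomorphism. For $T^2\times D^2$, the kernel is generated by the $\theta$-circle and is a direct complement of $\Pi$. By Theorem~\ref{torus}(2), the kernel for $W$ is also a direct complement of $\Pi$.

It remains to express $\Pi$ in our basis. Applying the last conclusion to the fillings given by the $F_{a,b}$, we find that $z-ax-by$ generates $H_1(T^3)/\Pi\cong\Z$ for all $a$ and $b$. This forces $x,y\in\Pi$, so $\Pi=\langle x,y\rangle$. Any direct complement of $\langle x,y\rangle$ is generated by an element $z-ax-by$.
\end{proof}

\section{Surgery on stabilized links}\label{surgery}

Let $Y$ be the contact connected sum of $N$ copies of $(T^3,\xi_1)$. The group $H=H_1(Y)$ has basis $x_i,y_i,z_i$, $i=1,\dots,N$. For $a,b\in\Z^N$ define
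$$K_{a,b}=\langle z_i-a_ix_i-b_iy_i \mid i=1,\dots,N\rangle\subset H.$$

\begin{defn}
A Legendrian link $L=L_1\cup\dots\cup L_m$ in $Y$ is {\em doubly stabilized} if there is a Legendrian link $L'_1\cup\dots\cup L'_m$ with $L_j=S_+S_-(L'_j)$ for all $j$, where the stabilizations take place in disjoint standard neighborhoods of the $L'_j$.
\end{defn}

\begin{prop}\label{fillings}
Let $(M,\xi)$ be obtained by Legendrian surgery on a doubly stabilized link $L\subset Y$, and let $V\subset H$ be spanned by the classes of its components.
\be
\item For every exact filling $W$ of $(M,\xi)$ there are $a,b\in\Z^N$ such that $H_1(W)\cong H/(V+K_{a,b})$. Moreover, $\pi_1(W)$ is a quotient of $\pi_1(Y)$ in which the components of $L$ are trivial.
\item There is one open book $(S,h)$ supporting $(M,\xi)$ such that, for all $a,b\in\Z^N$, some positive factorization of $h$ gives a Stein filling $W$ with $H_1(W)\cong H/(V+K_{a,b})$.
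\item Suppose the classes of the components of $L$ are linearly independent. If $W$ is an exact filling with $H_1(W)\cong H/(V+K_{a,b})$, then
$$b_2^+(W)=\rk(V\cap K_{a,b}).$$
\ee
\end{prop}

\begin{proof}
(1) After surgery on $L_1,\dots,L_{j-1}$, the knot $L_j$ is still of the form $S_+S_-(L'_j)$. Apply Theorem~\ref{mixed} to $L_m,L_{m-1},\dots,L_1$ in turn. By the remark following it, we obtain
$$W=W_0\cup_Y C,$$
where $W_0$ is an exact filling of $Y$, and $C$ is $Y\times[0,1]$ with 2-handles attached along $L$.

Next apply Theorem~\ref{sum} to the $N-1$ connected sum spheres of $Y$. It expresses $W_0$ as the result of attaching 1-handles to a weak filling of $N$ disjoint copies of $(T^3,\xi_1)$, with exact symplectic form. By Lemma~\ref{kernel}, this filling has $N$ components, each diffeomorphic to $T^2\times D^2$, and the $i$th component kills a class $z_i-a_ix_i-b_iy_i$. Hence $W_0$ is their boundary connected sum. In particular, $\pi_1(Y)\to\pi_1(W_0)$ is onto and $H_1(W_0)=H/K_{a,b}$. The 2-handles of $C$ then kill the components of $L$.

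\s\n
(2) Let $S_0$ be the boundary connected sum of $N$ copies of $P$, and let $h_0$ act as $\psi$ on each. Then $(S_0,h_0)$ supports $Y$. By including $L$ in the 1-skeleton of a contact cell decomposition, we get another supporting open book, with $L$ on a page. Each $L_j$ is homologically nontrivial in that page, and its page framing is its contact framing. These properties persist under positive stabilization, and by Giroux's theorem \cite{Gi} the two open books have a common positive stabilization, up to isotopy. We may therefore assume that $L$ lies in this way on a page of
$$(S,\ R_{\delta_l}\cdots R_{\delta_1}h_0),$$
where $S\supset S_0$ and $\delta_1,\dots,\delta_l$ are the stabilizing curves. The surgered manifold is supported by $(S,h)$, with
$$h=R_{L_m}\cdots R_{L_1}R_{\delta_l}\cdots R_{\delta_1}h_0.$$

Given $a$ and $b$, factor $h_0$ by using $F_{a_i,b_i}$ on the $i$th copy of $P$. The curves $\delta_j$ are null-homologous in $Y$, and $H_1(S)/\langle\delta_1,\dots,\delta_l\rangle\cong H_1(S_0)$. Dividing further by the curves of the $F_{a_i,b_i}$ gives $H/K_{a,b}$, compatibly with the map $H_1(S)\to H$. Dividing by the $L_j$ gives $H/(V+K_{a,b})$.

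\s\n
(3) We use rational coefficients. Put $d=\rk(V\cap K_{a,b})$, so that $b_1(W)=2N-m+d$. By the proof of (1), $W$ is homotopy equivalent to a 2-complex with Euler characteristic $1-N+m$. Therefore $b_2(W)=N+d$.

Since the classes $[L_j]$ are independent, Poincar\'e duality shows that every meridian of $L$ vanishes in $H_1(Y-L;\Q)$. Hence $b_1(M)=3N-m$. The map $H_1(M)\to H_1(W)$ is onto, because $H_1(W)$ is generated by loops in $Y-L$. By the exact sequence of $(W,M)$, the intersection form of $W$ has nullity $b_1(M)-b_1(W)=N-d$. It follows that
$$b_2^+(W)+b_2^-(W)=2d.$$

Finally, the intersection form of $W_0$ vanishes. So does that of $C$, since the independence of the $[L_j]$ implies that $H_2(Y)\to H_2(C)$ is onto. By Novikov additivity $W$ has signature zero, and $b_2^+(W)=d$.
\end{proof}

Proposition~\ref{fillings} puts no restriction on the link type of $L$. We use this to make $M$ hyperbolic.

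\begin{lemma}\label{hyperbolic}
Every nonempty link in $Y$ is homotopic to a link $J$ with the following property. If $L'$ is a Legendrian representative of $J$ and $k$ is sufficiently large, then Legendrian surgery on the link obtained by applying $(S_+S_-)^k$ to every component of $L'$ yields a hyperbolic manifold.
\end{lemma}

\begin{proof}
By a theorem of Myers \cite{My}, the link is homotopic to a link $J$ whose exterior is irreducible, boundary-irreducible, atoroidal and anannular. By Thurston's hyperbolization theorem, $Y-J$ has a complete hyperbolic metric of finite volume. On each component, the surgery coefficient decreases by $2$ whenever $k$ increases by $1$. The hyperbolic Dehn surgery theorem \cite{Th} now applies.
\end{proof}

\section{Proof of Theorem~\ref{betti}}

Proposition~\ref{fillings} lets us impose any linear relations we like on the $x_i$ and $z_i$. In addition it imposes relations $z_i=a_ix_i$, where the integers $a_i$ are chosen by the filling. Each $a_i$ occurs only once, whereas a Diophantine equation uses its unknowns repeatedly. The idea of the proof is that the relation
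$$c(e+f)=te+sf$$
forces $c=t=s$ when $e$ and $f$ are linearly independent. Thus the condition $b_1>1$ allows us to copy unknowns. This is in the spirit of von Staudt's construction of arithmetic from incidence relations.

\subsection{Groups with parameters}

A {\em linear system} $\mathcal{L}$ of size $N$ is a finite set of integer linear combinations of $x_1,z_1,\dots,x_N,z_N$. For $a\in\Z^N$, let $G(a)$ be the abelian group with these $2N$ generators, subject to the relations in $\mathcal{L}$ and to $z_i=a_ix_i$, $i=1,\dots,N$. If $V_{\mathcal{L}}\subset H$ is spanned by $\mathcal{L}$ and $y_1,\dots,y_N$, then
\begin{equation}\label{translate}
H/(V_{\mathcal{L}}+K_{a,b})\cong G(a)\quad\mbox{for all } a,b\in\Z^N.
\end{equation}

Suppose $w$ is an integer linear combination of the generators introduced so far. We can enlarge the system by a new index $i$ and the relation $x_i=w$. This does not change the group, and the new generator $z_i$ equals $a_iw$. We write it as $a_i\cdot w$, and give the parameter $a_i$ any convenient name. The element $a_i\cdot w$ may be used as often as we wish, but the parameter $a_i$ may not be used to multiply anything else.

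A {\em Diophantine system} $\mathcal{D}$ is a finite set of equations in integer unknowns $t_0,\dots,t_r$, each of one of the forms
$$t_i=1,\qquad t_i+t_j=t_k,\qquad t_it_j=t_k.$$
Any polynomial equation over $\Z$ is converted into such a system by naming the intermediate results of its evaluation. The theorem of Davis, Putnam, Robinson and Matiyasevich \cite{Ma} therefore takes the following form.

\begin{thm}[Davis-Putnam-Robinson-Matiyasevich]\label{dprm}
For every recursively enumerable set $E\subset\Z$ there is a Diophantine system such that $E$ is the set of values taken by $t_0$ on its solutions. No algorithm decides whether a given Diophantine system has a solution.
\end{thm}

\begin{lemma}\label{encode}
From a Diophantine system $\mathcal{D}$ one can compute a linear system such that $\rk G(a)\leq 2$ for all $a$, with equality for some $a$ if and only if $\mathcal{D}$ has a solution.
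\end{lemma}

\begin{proof}
Start with two indices and no linear relations. The group is then free abelian on $e=x_1$ and $f=x_2$. For $i=0,\dots,r$ introduce parameters $t_i,s_i,c_i$, set $u_i=t_i\cdot e$ and $v_i=s_i\cdot f$, and impose
$$c_i\cdot(e+f)=u_i+v_i.$$
For each equation of $\mathcal{D}$ impose one more relation:
$$
\begin{array}{ll}
u_i=e & \mbox{for the equation } t_i=1,\\
u_i+u_j=u_k & \mbox{for the equation } t_i+t_j=t_k,\\
d\cdot(u_i+f)=u_k+v_j\quad & \mbox{for the equation } t_it_j=t_k.
\end{array}
$$
In the last line, a new parameter $d$ is used for each equation.

The group $G(a)$ is the quotient of $\Z e\oplus\Z f$ by the vectors
\begin{equation}\label{vectors}
\begin{array}{ll}
(c_i-t_i)e+(c_i-s_i)f,\quad & (t_i-1)e,\\
(t_i+t_j-t_k)e, & (dt_i-t_k)e+(d-s_j)f,
\end{array}
\end{equation}
one for each relation imposed. Its rank is at most $2$, and is equal to $2$ exactly when all these vectors vanish. This happens if and only if $c_i=s_i=t_i$ for all $i$, each $d$ equals the corresponding $t_j$, and $(t_0,\dots,t_r)$ solves $\mathcal{D}$.
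\end{proof}

To treat $b_2^+$ we need an intersection of subgroups in place of the quotient in (\ref{translate}).

\begin{lemma}\label{dual}
From a linear system $\mathcal{L}$ one can compute a basis of a subgroup $V^*_{\mathcal{L}}\subset H$ such that $\rk(V^*_{\mathcal{L}}\cap K_{a,b})=\rk G(a)$ for all $a,b\in\Z^N$.
\end{lemma}

\begin{proof}
Let $\overline{H}=H/\langle y_1,\dots,y_N\rangle$, with the skew-symmetric form for which the pairs $(x_i,z_i)$ are a symplectic basis. Let $\overline{V}$ and $\overline{K}$ be the images of $V_{\mathcal{L}}$ and $K_{a,b}$. The subgroup $\overline{K}$ is spanned by the $z_i-a_ix_i$, and is its own orthogonal complement. Hence
$$\overline{V}^{\perp}\cap\overline{K}=(\overline{V}+\overline{K})^\perp,$$
which has the same rank as $\overline{H}/(\overline{V}+\overline{K})=G(a)$. Let $V^*_{\mathcal{L}}$ be the preimage of $\overline{V}^\perp$ in $H$. It does not depend on $a$ or $b$. The projection maps $K_{a,b}$ isomorphically onto $\overline{K}$, and so maps $V^*_{\mathcal{L}}\cap K_{a,b}$ isomorphically onto $\overline{V}^\perp\cap\overline{K}$.
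\end{proof}

\subsection{From equations to open books}

\begin{proof}[Proof of Theorem~\ref{betti}]
Fix, once and for all, a Legendrian handlebody diagram of a Stein filling of $(T^3,\xi_1)$, together with knots in the diagram which represent $x,y,z$. Then $N$ copies of the diagram describe $Y$, and the class in $H$ of any knot drawn in this diagram can be computed.

Given a Diophantine system $\mathcal{D}$, compute the linear system $\mathcal{L}$ of Lemma~\ref{encode} and a basis of $V$, where $V$ is either $V_{\mathcal{L}}$ or $V^*_{\mathcal{L}}$. List the Legendrian links in the diagram whose components represent this basis. For each one, stabilize every component once with each sign, and test whether Legendrian surgery on the result is hyperbolic. This test is algorithmic, by geometrization and \cite{Mn}; see also \cite{Ku}. By Lemma~\ref{hyperbolic} the search terminates. We obtain a Legendrian handlebody diagram of a Stein domain with hyperbolic boundary $(M,\xi)$. The algorithm of Akbulut and Ozbagci converts it into a positive factorization for an open book supporting $(M,\xi)$.

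Suppose $V=V_{\mathcal{L}}$. By parts (1) and (2) of Proposition~\ref{fillings} and by (\ref{translate}), the values of $b_1$ on the Stein fillings of $(M,\xi)$ are exactly the numbers $\rk G(a)$, $a\in\Z^N$. The same is true for exact fillings. By Lemma~\ref{encode}, there is a filling of either kind with $b_1>1$ if and only if $\mathcal{D}$ has a solution.

Suppose $V=V^*_{\mathcal{L}}$. By all three parts of Proposition~\ref{fillings} and by Lemma~\ref{dual}, the values of $b_2^+$ on the Stein fillings, or on the exact fillings, are again the numbers $\rk G(a)$. So there is a filling with $b_2^+>1$ if and only if $\mathcal{D}$ has a solution.

An algorithm for either problem would thus contradict Theorem~\ref{dprm}.
\end{proof}

\section{Proof of Theorem~\ref{universal}}

We modify the system of Lemma~\ref{encode} so that the torsion of $G(a)$ records the value of $t_0$.

\begin{lemma}\label{torsion}
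Let $E$ be a recursively enumerable set of positive integers. There is a linear system for which the groups $G(a)$ of rank at least $2$ are, up to isomorphism, exactly the groups $\Z^2\oplus\Z/n$ with $n\in E$.
\end{lemma}

\begin{proof}
We use the familiar fact that the values of $(2p+1)(3q+1)$, for $p,q\in\Z$, are exactly the nonzero integers. Indeed, neither factor can vanish. Conversely, given $n=2^jn'$ with $n'$ odd, choose the sign $\varepsilon$ so that $\varepsilon 2^j\equiv 1$ modulo $3$, and take $3q+1=\varepsilon 2^j$ and $2p+1=\varepsilon n'$.

Let $\mathcal{D}$ be a Diophantine system for $E$ as in Theorem~\ref{dprm}. Take the linear system of Lemma~\ref{encode}, and add one index, whose generator $x_i$ we call $g$. Introduce parameters $p,q,k$, and put
$$w=3\big(q\cdot(g+e)\big)+(g+e).$$
Now impose the two relations
$$2(p\cdot w)+w=u_0,\qquad k\cdot(g+f)=v_0.$$
Write $D=(2p+1)(3q+1)$. Then $G(a)$ is the quotient of $\Z e\oplus\Z f\oplus\Z g$ by the vectors (\ref{vectors}) and by
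\begin{equation}\label{two}
Dg+(D-t_0)e,\qquad kg+(k-s_0)f.
\end{equation}
Since $D\not=0$, the images of $e$ and $f$ span $G(a)\otimes\Q$.

Suppose $\rk G(a)\geq 2$. Then $e$ and $f$ are linearly independent in $G(a)$, so the vectors (\ref{vectors}) all vanish. By the proof of Lemma~\ref{encode}, $s_0=t_0=n$ for some $n\in E$. Eliminating $g$ from (\ref{two}) gives the relation
$$k(D-n)e=D(k-n)f.$$
Both coefficients must vanish. As $D\not=0$ we get $k=n$, and as $n\not=0$ we then get $D=n$. Both vectors in (\ref{two}) equal $ng$, and $G(a)\cong\Z^2\oplus\Z/n$.

Conversely, let $n\in E$. A solution of $\mathcal{D}$ with $t_0=n$ gives values of the old parameters for which the vectors (\ref{vectors}) vanish. Take $k=n$, and choose $p$ and $q$ with $D=n$. Then $G(a)\cong\Z^2\oplus\Z/n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{universal}]
Let $\mathcal{L}$ be the system of Lemma~\ref{torsion}. Choose a link in $Y$ whose components span $V_{\mathcal{L}}$. Fix a finite generating set of $\pi_1(Y)$, and for each pair of generators add a component representing their commutator. These components are null-homologous, so the span is unchanged. By Lemma~\ref{hyperbolic}, the link is homotopic to a doubly stabilized link $L$ on which Legendrian surgery gives a hyperbolic manifold $(M,\xi)$. Let $(S,h)$ be the open book of Proposition~\ref{fillings}(2).

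By Proposition~\ref{fillings}(1), every exact filling of $(M,\xi)$ has abelian fundamental group. The implication (1)$\Rightarrow$(2) follows from Lemma~\ref{torsion}, (\ref{translate}) and Proposition~\ref{fillings}(2). The implications (2)$\Rightarrow$(3)$\Rightarrow$(4) hold for any open book. Finally, if (4) holds, then $\Z^2\oplus\Z/n\cong G(a)$ for some $a$, by Proposition~\ref{fillings}(1) and (\ref{translate}). Lemma~\ref{torsion} gives $n\in E$.
\end{proof}

\section{Contrasting fillability and the topology of fillings}

Theorem~\ref{universal} has no analog for planar pages. Although a planar contact manifold can have infinitely many Stein fillings \cite{Ba}, they realize only finitely many homology groups \cite{BV}. Exactness also matters in our argument: Theorem~\ref{mixed} is false for strong fillings \cite{CM}, and Lemma~\ref{kernel} uses the exactness of the symplectic form.

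The main question we leave open is the one raised by \cite{HKM}. Let $\dehn$ be the monoid generated by the positive Dehn twists of $S$.

\begin{q}
Is there an algorithm which decides whether $(S,h)$ supports a Stein fillable contact structure? Is there one which decides whether $h\in\dehn$?
\end{q}

Our method of copying unknowns requires two independent homology classes, which explains the threshold in Theorem~\ref{betti}.

\begin{q}
Is it decidable whether a contact 3-manifold has a Stein filling with $b_2^+>0$?
\end{q}

In each of our examples, all exact fillings have the same Euler characteristic and the same signature. This follows from the decomposition $W=W_0\cup_Y C$.

\begin{q}
Is it decidable whether a contact 3-manifold has a Stein filling with given Euler characteristic and signature?
\end{q}

\begin{thebibliography}{HKM}

\bibitem[AO]{AO} S.\ Akbulut and B.\ Ozbagci, \textit{Lefschetz fibrations on compact Stein surfaces}, Geom.\ Topol.\ {\bf 5} (2001).

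\bibitem[AY]{AY} S.\ Akbulut and K.\ Yasui, \textit{Infinitely many small exotic Stein fillings}, J.\ Symplectic Geom.\ {\bf 12} (2014); arXiv:1208.1053.

\bibitem[Ba]{Ba} R.\ \.I.\ Baykur, \textit{Planar contact 3-manifolds with infinitely many Stein fillings}, arXiv:2607.21303.

\bibitem[BV]{BV} R.\ \.I.\ Baykur and J.\ Van Horn-Morris, \textit{Fillings of genus-1 open books and 4-braids}, Int.\ Math.\ Res.\ Not.\ (2018); arXiv:1604.02945.

\bibitem[CM]{CM} A.\ Christian and M.\ Menke, \textit{A JSJ-type decomposition theorem for symplectic fillings of contact 3-manifolds}, arXiv:1807.03420.

\bibitem[CE]{CE} K.\ Cieliebak and Y.\ Eliashberg, \textit{From Stein to Weinstein and back}, Amer.\ Math.\ Soc.\ Colloq.\ Publ.\ {\bf 59}, 2012.

\bibitem[El1]{El1} Y.\ Eliashberg, \textit{Filling by holomorphic discs and its applications}, in Geometry of low-dimensional manifolds 2, London Math.\ Soc.\ Lecture Note Ser.\ {\bf 151}, 1990.

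\bibitem[El2]{El2} Y.\ Eliashberg, \textit{On symplectic manifolds with some contact properties}, J.\ Differential Geom.\ {\bf 33} (1991).

\bibitem[EP]{EP} Y.\ Eliashberg and L.\ Polterovich, \textit{New applications of Luttinger's surgery}, Comment.\ Math.\ Helv.\ {\bf 69} (1994).

\bibitem[Et]{Et} J.\ Etnyre, \textit{Planar open book decompositions and contact structures}, Int.\ Math.\ Res.\ Not.\ (2004).

\bibitem[Ge]{Ge} S.\ Gervais, \textit{A finite presentation of the mapping class group of a punctured surface}, Topology {\bf 40} (2001).

\bibitem[Gi]{Gi} E.\ Giroux, \textit{G\'eom\'etrie de contact: de la dimension trois vers les dimensions sup\'erieures}, Proceedings of the ICM (Beijing, 2002), Vol.\ II.

\bibitem[Go]{Go} R.\ Gompf, \textit{Handlebody construction of Stein surfaces}, Ann.\ of Math.\ {\bf 148} (1998).

\bibitem[HKM]{HKM} K.\ Honda, W.\ Kazez and G.\ Mati\'c, \textit{Right-veering diffeomorphisms of compact surfaces with boundary}, Invent.\ Math.\ {\bf 169} (2007).

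\bibitem[Ku]{Ku} G.\ Kuperberg, \textit{Algorithmic homeomorphism of 3-manifolds as a corollary of geometrization}, Pacific J.\ Math.\ {\bf 301} (2019).

\bibitem[LT]{LT} E.\ Liberman and M.\ Teicher, \textit{The Hurwitz equivalence problem is undecidable}, arXiv:math/0511153.

\bibitem[LP]{LP} A.\ Loi and R.\ Piergallini, \textit{Compact Stein surfaces with boundary as branched covers of $B^4$}, Invent.\ Math.\ {\bf 143} (2001).

\bibitem[Mn]{Mn} J.\ Manning, \textit{Algorithmic detection and description of hyperbolic structures on closed 3-manifolds with solvable word problem}, Geom.\ Topol.\ {\bf 6} (2002).

\bibitem[Ma]{Ma} Yu.\ Matiyasevich, \textit{Hilbert's tenth problem}, MIT Press, 1993.

\bibitem[My]{My} R.\ Myers, \textit{Excellent 1-manifolds in compact 3-manifolds}, Topology Appl.\ {\bf 49} (1993).

\bibitem[Oz]{Oz} B.\ Ozbagci, \textit{Legendrian surgery on the unit cotangent bundle of the Klein bottle and infinitely many Stein fillings}, arXiv:2611.19217.

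\bibitem[OS]{OS} B.\ Ozbagci and A.\ Stipsicz, \textit{Contact 3-manifolds with infinitely many Stein fillings}, Proc.\ Amer.\ Math.\ Soc.\ {\bf 132} (2004).

\bibitem[Pl]{Pl} O.\ Plamenevskaya, \textit{Contact structures with distinct Heegaard Floer invariants}, Math.\ Res.\ Lett.\ {\bf 11} (2004).

\bibitem[Th]{Th} W.\ Thurston, \textit{Three-dimensional manifolds, Kleinian groups and hyperbolic geometry}, Bull.\ Amer.\ Math.\ Soc.\ {\bf 6} (1982).

\bibitem[We]{We} C.\ Wendl, \textit{Strongly fillable contact manifolds and $J$-holomorphic foliations}, Duke Math.\ J.\ {\bf 151} (2010).

\end{thebibliography}

\end{document}
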